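# Generic regularity of free boundaries in all dimensions for the classical, thin and fractional obstacle problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension, the free boundary of the classical obstacle problem is smooth for an open, dense and prevalent set of positive boundary data. This is Schaeffer's conjecture (1974), previously known up to dimension five. We prove the same for the Signorini problem, and for generic obstacles in the obstacle problem for $(-\Delta)^s$ with $s\le 1/2$. For $s>1/2$ we prove it in the whole space for strictly superharmonic obstacles. The main tool is a weighted positivity inequality for Riesz potentials, applied to the difference of two singular solutions.

## 1. Introduction

Burkovska and Gunzburger [BG] study nonlocal obstacle problems, compare them with the fractional and classical ones, and ask how regular the solution and its Lagrange multiplier are. Near regular free boundary points the fractional and classical problems are now well understood. Degenerate points can occur even for smooth data, and the central question is whether they occur for typical data.

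### The problems

Let $n\ge3$, let $\Omega\subset\mathbb R^n$ be a bounded smooth domain, and fix $\ell\in\{0,1,\dots,\infty\}$. Each problem has a space $X$ of data and an open set $X_+\subset X$ of admissible data.

* **(C) Classical problem** ($s=1$): $\Delta u=\mathbf 1_{\{u>0\}}$ and $u\ge0$ in $\Omega$, with $u=g$ on $\partial\Omega$. Here $X=C^\ell(\partial\Omega)$ and $X_+=\{g>0\}$.
* **(S) Signorini problem** ($s=\frac12$): $\mathbf B$ is the unit ball of $\mathbb R^{n+1}$ and $\Omega=\mathbf B\cap\{x_{n+1}=0\}$. The solution $u$ is the least superharmonic function with $u\ge0$ on $\Omega$ and $u=g$ on $\partial\mathbf B$. Here $X$ consists of the $g\in C^\ell(\partial\mathbf B)$ even in $x_{n+1}$, and $X_+=\{g>0\text{ on }\partial\Omega\}$.
* **(F) Fractional problem** ($0<s<1$): $\min\{(-\Delta)^su-f,\,u-\psi\}=0$ in $\Omega$ and $u=0$ outside, with $f\in C^\infty(\overline\Omega)$ fixed. Here $X=C^\infty(\overline\Omega)$ and $X_+=\{\psi<0\text{ on }\partial\Omega\}$. This is the problem of [BG, §4.1].
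* **(F∞) Whole-space problem** ($0<s<1$): $\min\{(-\Delta)^su,\,u-\psi\}=0$ in $\mathbb R^n$ and $u\to0$ at infinity, with $\psi<0$ outside $\Omega$. The solution depends only on $\psi|_{\overline\Omega}$. We take $X,X_+$ as in (F) and put $f=0$.

On $\Omega$, let $v=u$ in (C) and (S), and $v=u-\psi$ otherwise. The contact set is $\Lambda=\{v=0\}$. The multiplier $\lambda$ is $\mathbf 1_\Lambda$ in (C), $-\partial_{n+1}u(\cdot,0^+)$ in (S), and $(-\Delta)^su-f$ otherwise.

A free boundary point is *regular* if its blow-up is a positive multiple of $(e\cdot x)_+^{1+s}$. The remaining free boundary points are called *degenerate*. For $s<1$ we also call degenerate the interior points of $\Lambda$ where $\lambda=0$. A degenerate point $x_0$ is *quadratic* if $v(x_0+x)=p(x)+o(|x|^2)$ for a nonzero quadratic form $p\ge0$.

### Previous results

Schaeffer [Sc] conjectured that generic solutions of the classical problem have smooth free boundaries. This was proved by Monneau [Mo] for $n=2$, by Figalli, Ros-Oton and Serra [FRS] for $n\le4$, and in a recent preprint of Kim [Ki] for $n=5$.

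For the thin and fractional problems, generic regularity was proved by Fernández-Real and Ros-Oton [FR] for $n=1$. For $n\le3$ it is due to Fernández-Real and Torres-Latorre [FT] (Signorini) and to Carducci and Colombo [CC] (all $s$). In higher dimensions only bounds on the size of the generic degenerate set were known.

### New results

A subset of $X$ is *shy* if it lies in a Borel set all of whose translates are null for some compactly supported probability measure [HSY]. Its complement is called *prevalent*. Shy sets have empty interior.

**Theorem 1.** *Let $n\ge3$. Consider (C), or (S), or one of (F), (F∞) with $0<s\le\frac12$. The set of data in $X_+$ whose solution has a degenerate point is closed in $X_+$, nowhere dense and shy. For all other data in $X_+$, the free boundary is a compact $C^\infty$ hypersurface of $\Omega$ (possibly empty) and $\lambda>0$ in the interior of $\Lambda$.*

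**Theorem 2.** *Let $n\ge3$ and $\frac12<s<1$. In (F) and (F∞), the set of obstacles whose solution has a quadratic point is shy. In (F∞), the conclusions of Theorem 1 hold within the open set of $\psi\in X_+$ with $\Delta\psi<0$ on $\{\psi\ge0\}$.*

The earlier works obtain genericity by treating almost every member of a monotone one-parameter family. We use families with more parameters and make no claim about each individual monotone family. We do not treat points of higher order when $s>\frac12$, or the finite-horizon kernels of [BG].

### Idea of the proof

Take two solutions with degenerate points and move both points to the origin. The differences $z=v-v'$ and $\mu=\lambda-\lambda'$ satisfy $z\mu\le0$ and $z=O(|x|^2)$. Suppose that $z=I\mu+P$, where $I=(-\Delta)^{-s}$ and $P$ is affine. Then $z$ is $I\mu$ minus its first-order Taylor polynomial. We show that this renormalized potential is a *positive* operator for a suitable power weight. Together with $z\mu\le0$, this forces $\mu=0$ and $P=0$.

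A stable local version of this argument shows that degeneracy at a prescribed point imposes $n+1$ conditions. The point itself has only $n$ degrees of freedom.

The sign $z\mu\le0$ also underlies the monotonicity formulas of [Mo, FS]. Weighted positivity with the fundamental solution as weight was studied by Maz'ya and by Eilertsen [Ei]. The passage from a cone condition to a Lipschitz graph is familiar from inertial manifolds [MS].

## 2. Preliminaries

Let $I\mu=c_{n,s}|x|^{2s-n}*\mu$ be the inverse of $(-\Delta)^s$. For compact $K$, let $H^{-s}_K$ be the space of elements of $H^{-s}(\mathbb R^n)$ supported in $K$. A function that is $H^s$ near $K$ *vanishes on $K$* if it annihilates $H^{-s}_K$.

We write $a\in X_+$ for the datum. In all four problems,
$$v_a=G\lambda_a+\phi_a,\qquad v_a\ge0,\quad\lambda_a\ge0,\quad v_a\lambda_a=0\qquad\text{in }\Omega. \tag{1}$$
Here $\phi_a\in C^\infty(\Omega)$ is the solution of the unconstrained linear problem minus the obstacle. It is continuous and affine in $a$. The Green operator has the form $G=I-\mathcal R$. For compact $K\subset\Omega$, the map $\mathcal R:H^{-s}_K\to C^\infty(\Omega)$ is continuous by interior estimates, and both $\langle\mu,G\mu\rangle$ and $\langle\mu,I\mu\rangle$ are comparable to $\|\mu\|_{H^{-s}}^2$ on $H^{-s}_K$.

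The multiplier $\lambda_a$ is bounded. The function $v_a\in C(\overline\Omega)$ is positive on $\partial\Omega$ and depends continuously on $a$, by comparison. Hence $\Lambda_a$ is compact, and any neighbourhood $U\Subset\Omega$ of it contains $\Lambda_{a'}$ for $a'$ near $a$. By (1),
$$(v_a-v_{a'})(\lambda_a-\lambda_{a'})\le0 .$$
Integrating gives, for $a'$ near $a$,
$$\|\lambda_a-\lambda_{a'}\|_{H^{-s}}\le C\|\phi_a-\phi_{a'}\|_{C^1(\overline U)}, \tag{2}$$
with $C$ locally uniform in $a$.

For $s<1$, the function $I\lambda_a$ solves a whole-space problem with a smooth obstacle equal to $\mathcal R\lambda_a-\phi_a$ near $\Lambda_a$. So the local theory for (F∞) also applies to (S) and (F). We use the following known facts.

* **(K1)** Near a regular point the free boundary is a $C^\infty$ hypersurface [Ca, KN, JN, KRS]. The set of pairs $(a,x_0)$ with $x_0$ degenerate is closed in $X_+\times\Omega$, by upper semicontinuity of the Weiss energy [We] or of the frequency [CSS].
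* **(K2)** In (C), every degenerate point is quadratic, with $\Delta p=1$ [Ca]. If $p$ has rank one, then $v(x_0+x)=p(x)+O(|x|^{2+\alpha})$ for some $\alpha>0$. See [FS, Lemma 2.6 and Proposition 2.10(b)]. Their $L^2$ bound gives this pointwise bound because $|v(x_0+\cdot)-p|$ is subharmonic.
* **(K3)** For $s<1$, $v\in C^{1,s}_{\rm loc}$ and $\lambda$ is continuous. A degenerate point is either quadratic or satisfies $v(x_0+x)=O(|x|^{2+\alpha})$ for some $\alpha>0$. See [CSS], [GP] and [GR, Theorem 1.2].

**Lemma 3.** *Let $s<1$, $\lambda(0)=0$ and $v=O(|x|^\kappa)$, where $2\le\kappa<2+2s$. Then $\lambda=O(|x|^{\kappa-2s})$.*

*Proof.* Multiply $v$ by a cutoff. Then $\lambda-(-\Delta)^sv$ is smooth near $0$. Let $J=c|y|^{-n-2s}$ be the kernel of $(-\Delta)^s$, and let $\varphi_r$ be the standard radial mollifier on $B_r$. At a contact point $x\in \overline B_r$,
$$\lambda(x)-\lambda*\varphi_r(x)=O(r^2)-\int v(x+y)\big(J+(-\Delta)^s\varphi_r\big)(y)\,dy .$$
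The bracket is $O(r^2|y|^{-n-2s-2})$ for $|y|>2r$, and $|(-\Delta)^s\varphi_r|\le Cr^{-n-2s}$. Therefore
$$\lambda(x)-\lambda*\varphi_r(x)=O(r^{\kappa-2s})-\int_{B_{2r}}v(x+y)J(y)\,dy .$$
Taking $x=0$ gives $\lambda*\varphi_r(0)=O(r^{\kappa-2s})$. For general $x$, use $v\ge0$ and $\lambda*\varphi_r(x)\le C\lambda*\varphi_{4r}(0)$. ∎

## 3. A weighted positivity inequality

### 3.1 The renormalized potential

Write $x=e^t\theta$ with $\theta\in S=S^{n-1}$. For a distribution $\mu$ and a function $z$, put $m_\tau=e^{(2s-\tau)t}\mu(e^t\theta)$ and
$$\|\mu\|_\tau=\|m_\tau\|_{H^{-s}(\mathbb R\times S)},\qquad |z|_\tau=\|e^{-\tau t}z(e^t\theta)\|_{H^s(\mathbb R\times S)},$$
$$\langle\mu,z\rangle_\tau=\int\mu\,z\,|x|^{2s-n-2\tau}dx .$$
Then $|\langle\mu,z\rangle_\tau|\le C\|\mu\|_{\tau\mp\varepsilon}|z|_{\tau\pm\varepsilon}$.

Let $T_D\mu$ be the Taylor polynomial of degree $D$ of $I\mu$ at $0$, defined by differentiating the kernel. If $\mu$ is supported in $\overline B_2$ and $\tau>D$, its coefficients are bounded by $C\|\mu\|_\tau$. Set
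$$I^\circ\mu=I\mu-T_1\mu .$$

Let $Y$ be a spherical harmonic of degree $j$. For $2s-n-j<\operatorname{Re}\omega<j$, Bochner's formula gives the classical identity $I(|x|^{\omega-2s}Y)=M_j(\omega)|x|^\omega Y$, where
$$\frac1{M_j(\omega)}=4^sR\Big(\frac{j-\omega}2\Big)R\Big(\frac{j+\omega+n-2s}2\Big),\qquad R(\zeta)=\frac{\Gamma(\zeta+s)}{\Gamma(\zeta)} . \tag{3}$$
By Stirling's formula, uniformly for $1\le\tau\le2$,
$$M_j(\tau+i\xi)=(1+o(1))(1+j^2+\xi^2)^{-s}\qquad\text{as }j+|\xi|\to\infty. \tag{4}$$

For $\mu\in C_c^\infty(\mathbb R^n\setminus\{0\})$, represent $I\mu$ by Mellin inversion and move the contour to $\operatorname{Re}\omega=\tau\in(1,2)$. The poles crossed are $\omega=j=0$ and $\omega=j=1$, and they contribute $T_1\mu$. Thus $I^\circ$ has multiplier $M_j$ on this line. In particular $|I^\circ\mu|_\tau\le C_\tau\|\mu\|_\tau$, and
$$\langle\mu,I^\circ\mu\rangle_\tau=\int_{\mathbb R}\sum_j\operatorname{Re}M_j(\tau+i\xi)\,\|(\hat m_\tau)_j(\xi)\|_{L^2(S)}^2\,d\xi . \tag{5}$$
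The hat is the unitary Fourier transform in $t$, and the subscript $j$ denotes the component of degree $j$. Both statements extend by density.

On the line $\operatorname{Re}\omega=2$, only $M_0$ and $M_2$ can have a pole. By (3), their singular parts are $c_j/(2-\omega)$ with $c_j\ge0$. These are purely imaginary on the line. So $\operatorname{Re}M_j(2+i\xi)$ extends to a smooth even function of $\xi$, and we always use this extension.

**Lemma 4.** *The following hold in every dimension $n\ge2$.*

*(a) If $s<\frac12$ and $1+2s<\sigma<2$, then $\operatorname{Re}M_j(\sigma+i\xi)>0$ for all $j,\xi$.*

*(b) If $s=\frac12$ and $\sigma=2$, the same holds for $(j,\xi)\ne(1,0)$. Moreover $\operatorname{Re}M_1(2+i\xi)\ge c\xi^2$ for $|\xi|\le1$.*

*Proof.* For $\operatorname{Im}\zeta>0$, Euler's product and telescoping give
$$0<\arg R(\zeta)=\sum_{l\ge0}\big[\arg(\zeta+l)-\arg(\zeta+l+s)\big]<\arg\zeta . \tag{6}$$
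Let $\omega=\sigma+i\xi$, and assume first that $\xi>0$. By (6), the second factor $R$ in (3) has argument $\vartheta\in(0,\pi/2)$, and the first lies in the open lower half-plane. We claim that the first has positive real part.

For $j\ge2$ this follows from (6). For $j=0,1$, put $\zeta=(\omega-j)/2$. The reflection formula gives
$$R(-\zeta)=R(1+\zeta-s)\,\frac{\sin\pi\zeta}{\sin\pi(\zeta-s)} .$$
The quotient of sines is a positive multiple of
$$\cos\pi s\,\cosh\pi\xi-\cos\pi(\sigma-j-s)-i\sin\pi s\,\sinh\pi\xi . \tag{7}$$
Since $s\le\frac12$ and $\sigma-j-s\in[s,2-s]$, this has argument in $[-\pi/2,0)$. The factor $R(1+\zeta-s)$ has argument in $(0,\pi/2)$, which proves the claim.

It follows that $\arg(1/M_j)\in(\vartheta-\pi/2,\vartheta)$. By symmetry, $\operatorname{Re}M_j>0$ for all $\xi\ne0$. At $\xi=0$, positivity follows directly from (3) and (7) in case (a), and from (3) for $j\ge3$ in case (b).

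In case (b) with $j\le2$, (6) shows that $\vartheta$ is comparable to $\xi$ for small $\xi>0$. Hence $\operatorname{Re}M_j\ge c\xi|M_j|$. At $\omega=2$, the functions $M_0$ and $M_2$ have simple poles and $M_1$ has a simple zero. This gives the remaining assertions. ∎

### 3.2 The inequality

A *type* consists of a linear subspace $V\subset\mathbb R^n$ of codimension $k\ge0$ with
$$s_V:=s-\tfrac k2\le\tfrac12,$$
together with the following exponents.

* *Subcritical type* ($s_V<\frac12$): $\max\{1,1+2s_V\}<\sigma<2$, $\beta=0$ and $D=1$.
* *Critical type* ($(s,k)=(\frac12,0)$ or $(1,1)$): $\sigma=2$, $0<\beta<1$ and $D=2$. If $k=1$ we take $V=\{x_n=0\}$.

In both cases put $\varepsilon=\beta/5$, $\kappa=2+\beta/2$, and
$$W=\{x\in\overline B_1:\operatorname{dist}(x,V)\le\delta|x|^{1+\beta}\}.$$
The constants in Sections 3 and 4 depend only on $n,s,k,\sigma,\beta$. In particular they do not depend on $\delta$ once it is small.

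**Proposition 5.** *For small $\delta>0$, every $\mu$ supported in $W$ with $\|\mu\|_{\sigma+\varepsilon}<\infty$ satisfies*
$$\langle\mu,I^\circ\mu\rangle_\sigma\ge c\,\|\mu\|_{\sigma-\varepsilon}^2 .$$

*Proof.* Put $m=m_\sigma$ and $N=\|\mu\|_{\sigma-\varepsilon}=\|e^{\varepsilon t}m\|_{H^{-s}}$. For $f\in H^{-s}(S)$ let
$$q_\xi(f)=\sum_j\operatorname{Re}M_j(\sigma+i\xi)\|f_j\|_{L^2}^2,\qquad [f]_\xi^2=\sum_j(1+j^2+\xi^2)^{-s}\|f_j\|_{L^2}^2 .$$
We have
$$\langle\mu,I^\circ\mu\rangle_\sigma\ge\int q_\xi(\hat m(\xi))\,d\xi . \tag{8}$$
For $\sigma<2$ this is (5). For $\sigma=2$ and $\mu\in C_c^\infty(B_2\setminus\{0\})$, discard the nonnegative terms $\operatorname{Re}\,c_j/(2-\tau-i\xi)$ in (5) and let $\tau\uparrow2$. Both sides of (8) are continuous in $\|\mu\|_{2+\varepsilon}$, so the general case follows by density.

Let $\mathcal H_\delta$ be the space of $f\in H^{-s}(S)$ supported in $\{\operatorname{dist}(\theta,V)\le\delta\}$. Then $\hat m(\xi)\in\mathcal H_\delta$ for almost every $\xi$.

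**Step 1: the form on $\mathcal H_0$.** If $s_V\le0$, then $\mathcal H_0=\{0\}$, since a submanifold of codimension $k\ge2s$ has zero $H^s$ capacity. If $k=0$, Lemma 4 applies directly.

In the remaining case, $k=1$ and $s>\frac12$. By the trace theorem, $\mathcal H_0$ consists of the distributions $g\otimes\delta_0$ with $g\in H^{-s_V}(S\cap V)$. Since $2s-n=2s_V-(n-1)$, the kernel of $I^\circ$ restricted to $V\times V$ is a positive multiple of the corresponding kernel for the parameters $(n-1,s_V)$. Hence $q_\xi(g\otimes\delta_0)$ is a fixed positive multiple of the form $q_\xi(g)$ for those parameters. This holds for $\sigma<2$, then for $\sigma=2$ and $\xi\ne0$ by continuity in $\sigma$, and finally at $\xi=0$ by continuity in $\xi$. So Lemma 4 applies again.

Thus $q_\xi>0$ on $\mathcal H_0\setminus\{0\}$, except for critical types at $\xi=0$.

**Step 2: compactness.** Let $\Xi\subset\mathbb R$ be compact and let $\mathcal Y\subset H^{-s}(S)$ be a closed subspace. Suppose $q_\xi>0$ on $(\mathcal Y\cap\mathcal H_0)\setminus\{0\}$ for $\xi\in\Xi$. We claim that $q_\xi(f)\ge c[f]_\xi^2$ for $f\in\mathcal Y\cap\mathcal H_\delta$ and $\xi\in\Xi$, if $\delta$ is small.

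By (4), $q_\xi$ is norm-continuous in $\xi$ and is the sum of a coercive form and a form of finite rank. If the claim fails, there are $\xi_i\to\xi$, $\delta_i\to0$ and unit vectors $f_i\in\mathcal Y\cap\mathcal H_{\delta_i}$ with $\limsup q_\xi(f_i)\le0$ and $f_i\rightharpoonup f$. Then $f\in\mathcal Y\cap\mathcal H_0$ and $q_\xi(f)\le0$, so $f=0$. The finite-rank part therefore tends to zero, which contradicts coercivity.

The same proof works after adding to $q_\xi$ a continuous family of finite-rank forms.

For large $|\xi|$, (4) gives $q_\xi\ge c[\,\cdot\,]_\xi^2$ on all of $H^{-s}(S)$. Together with (8), this proves the proposition for subcritical types.

**Step 3: the type $(s,k)=(\frac12,0)$.** Lemma 4(b) and (4) give $q_\xi\ge c\min(\xi^2,1)[\,\cdot\,]_\xi^2$. For either critical type, $m$ is supported in $\{t\le0\}$, so
$$(1-e^{-\varepsilon})N\le\|e^{\varepsilon t}(m-m(\cdot+1))\|_{H^{-s}}\le C\|m-m(\cdot+1)\|_{H^{-s}} .$$
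Consequently
$$N^2\le C\int\min(\xi^2,1)\,[\hat m(\xi)]_\xi^2\,d\xi, \tag{9}$$
and the proposition follows in this case.

**Step 4: the type $(s,k)=(1,1)$.** Here
$$\operatorname{Re}M_j(2+i\xi)=\frac1{2j+n-2}\Big[\frac{j-2}{(j-2)^2+\xi^2}+\frac{j+n}{(j+n)^2+\xi^2}\Big],$$
with the first fraction in the bracket omitted for $j=2$. Thus $q_\xi-q_0=O(\xi^2)$ as forms on $H^{-1}(S)$. On degrees $j\ne2$, $q_0$ is the form of $(-\Delta_S-2n)^{-1}$.

For $i<n$ put $\nu_i=\theta_i\,\delta_0(\theta_n)\in\mathcal H_0$. These distributions are odd, so they have no component of degree two. Since $\Delta(x_i|x_n|)=2x_i\delta_0(x_n)$, we obtain
$$L_i'(f):=q_0(f,\nu_i)=-\tfrac12\langle f,\theta_i|\theta_n|\rangle .$$
In particular $L_i'=0$ on $\mathcal H_0$. Let $L_i(f)$ be the multiple of $\langle f,\theta_i\rangle$ with $L_i(\nu_i)=1$. Then $\Pi f=\sum_{i<n}L_i(f)\nu_i$ is a projection.

Fix an even $\varrho\in C_c^\infty(-1,1)$ with integral one, and let $\gamma(\xi)=\int\varrho(t)e^{-i\xi t}dt$. Define
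$$\tilde q_\xi(f)=q_\xi(f)-2\gamma(\xi)^2\operatorname{Re}\sum_{i<n}L_i'(f)\overline{L_i(f)} .$$
Then $\tilde q_\xi=q_\xi$ on $\mathcal H_0$, $\tilde q_0(f)=q_0(f-\Pi f)$, and $\tilde q_\xi-\tilde q_0=O(\xi^2)$.

By Step 1 and Lemma 4(b), $q_0$ is positive on $(\mathcal H_0\cap\ker\Pi)\setminus\{0\}$, and $q_\xi(\Pi f)\ge c\xi^2\|\Pi f\|^2$ for $|\xi|\le1$. By Step 2, $q_0$ is coercive on $\mathcal H_\delta\cap\ker\Pi$. For $f\in\mathcal H_\delta$ and $f'=f-\Pi f$ it follows that
$$\tilde q_\xi(f)\ge c\|f'\|^2+c\xi^2\|\Pi f\|^2-C\xi^2\|f'\|\,\|f\|\ge c'\xi^2\|f\|^2$$
for $|\xi|\le\xi_0$, with $\xi_0>0$ independent of $\delta$. For large $|\xi|$ we use (4) and the rapid decay of $\gamma$. On the remaining compact range we use Step 2. Altogether,
$$\tilde q_\xi(f)\ge c\min(\xi^2,1)[f]_\xi^2\qquad(f\in\mathcal H_\delta).$$
By (9), $\int\tilde q_\xi(\hat m)\,d\xi\ge cN^2$.

It remains to estimate the correction. For Lipschitz $Y$ on $S$, put $m^Y(t)=\langle m,\varrho(t-\cdot)Y\rangle$. This vanishes for $t>1$, and $|m^Y(t)|\le C_Ye^{-\varepsilon t}N$.

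Suppose that $Y=0$ on $\{\theta_n=0\}$. Without changing $m^Y(t)$, we may cut $Y$ off to a strip of width $C\delta e^{\beta t}$ around this equator. The result has bounded gradient, hence $H^1$ norm at most $C_Y(\delta e^{\beta t})^{1/2}$. Therefore
$$|m^Y(t)|\le C_Y\delta^{1/2}e^{(\beta/2-\varepsilon)t}N,\qquad|\langle m,Y\rangle|=\Big|\int m^Ydt\Big|\le C_Y\delta^{1/2}N . \tag{10}$$
By Plancherel's theorem, and since $\beta/2>2\varepsilon$,
$$\Big|\int(q_\xi-\tilde q_\xi)(\hat m)\,d\xi\Big|\le C\sum_{i<n}\int_{-\infty}^1\big|m^{\theta_i|\theta_n|}\,m^{\theta_i}\big|\,dt\le C\delta^{1/2}N^2 .$$
For small $\delta$ this is absorbed, and (8) finishes the proof. ∎

## 4. Directions that differences of degenerate solutions avoid

Fix a type. Let $\rho=1/(40n)$, and choose $\chi\in C_c^\infty(B_{3\rho})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{2\rho}$. For a pair $\mathbf w=(z,\mu)$ on $B_1$ define the seminorm
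$$\|\mathbf w\|_*=\|\chi\mu\|_{H^{-s}}+\|z\|_{H^s(B_{4\rho})}+\|z-I(\chi\mu)\|_{C^3(\overline B_\rho)} .$$
We consider only pairs for which it is finite.

Call $\mathbf w$ *flat* if $z$ is continuous, $\mu$ is bounded and zero outside $W$, and
$$z(x)=O(|x|^\kappa),\qquad\|\mu(r\,\cdot)\|_{L^2(S)}=O(r^{\kappa-2s}).$$
The implied constants may depend on the pair. Let $\mathcal N$ be the set of flat pairs with $z\mu\le0$. It is invariant under scalar multiplication.

Let $\mathcal P$ be the space of affine functions. If $(s,k)=(1,1)$, enlarge it by the harmonic polynomials $x_ix_n$, $i<n$. Thus $d:=\dim\mathcal P$ is $2n$ in that case and $n+1$ otherwise.

Let $F\subset W$ be compact and $P\in\mathcal P$. By Lax–Milgram there is a unique $\bar\mu\in H^{-s}_F$ such that $\bar z=I\bar\mu+P$ vanishes on $F$. Moreover $\|\bar\mu\|_{H^{-s}}\le C|P|$. The pair $\bar{\mathbf w}_P=(\bar z,\bar\mu)$ is linear in $P$.

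**Proposition 6.** *If $\delta$ is small, then $\operatorname{dist}_*(\bar{\mathbf w}_P,\mathcal N)\ge c|P|$ for all $P\in\mathcal P$.*

*Proof.* Let $\mathbf w=(z,\mu)\in\mathcal N$ and $\eta=\|\mathbf w-\bar{\mathbf w}_P\|_*$. Glue the two pairs by setting
$$\nu=\chi\mu+(1-\chi)\bar\mu,\qquad y=I\nu+P=\bar z+I\big(\chi(\mu-\bar\mu)\big).$$
Then $\nu$ is supported in $W$, and $\|\nu\|_{\sigma+\varepsilon}<\infty$ because $\sigma+\varepsilon<\kappa$. Put $N=\|\nu\|_{\sigma-\varepsilon}$.

The function $e=y-z$ satisfies
$$\|e\|_{H^s(B_{4\rho})}+\|e\|_{C^3(\overline B_\rho)}\le C\eta .$$
Let $E$ be its Taylor polynomial of degree $D$ at $0$, so $|E|\le C\eta$. Since $\kappa>D$, we have $y=E+o(|x|^D)$.

On the other hand, expanding the kernel shows that the mean of $|I\nu-T_D\nu|$ over $B_{2r}\setminus B_r$ is at most
$$Cr^D\int|\chi\mu|(x)\,|x|^{2s-n-D}\min(1,r/|x|)\,dx+O(r^{D+1}).$$
This is $o(r^D)$ by flatness and dominated convergence. As $\deg P\le D$, we conclude that
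$$P+T_D\nu=E,\qquad I^\circ\nu=y-E+Q,\qquad\text{where }Q:=T_D\nu-T_1\nu . \tag{11}$$

Now write
$$\begin{aligned}\langle\nu,y-E\rangle_\sigma={}&\langle\chi\mu,z\rangle_\sigma+\langle\chi\mu,e-E\rangle_\sigma\\&+\langle(1-\chi)\bar\mu,\bar z\rangle_\sigma+\big\langle(1-\chi)\bar\mu,\,I(\chi(\mu-\bar\mu))-E\big\rangle_\sigma .\end{aligned}$$

* The first term is nonpositive.
* The second is at most $C\eta\|\chi\mu\|_{\sigma-\varepsilon}\le C\eta(N+|P|)$. Indeed, $e-E$ vanishes to order $D+1>\sigma+\varepsilon$, so after a cutoff in $B_{4\rho}$ its norm $|\cdot|_{\sigma+\varepsilon}$ is at most $C\eta$.
* The third is zero, because $\bar z$ vanishes on $F$ and the weight is smooth on the support of $1-\chi$.
* The fourth is at most $C\eta|P|$.

Proposition 5 and (11) therefore give
$$cN^2\le C\eta(N+|P|)+\langle\nu,Q\rangle_\sigma . \tag{12}$$

For subcritical types $Q=0$. For critical types, let $m$ be the density $m_2$ associated with $\nu$, and let $\mathsf A=\langle m,\theta\otimes\theta\rangle$. Differentiating the kernel gives
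$$\nabla^2Q=c\big[(n+2-2s)\mathsf A-(\operatorname{tr}\mathsf A)\mathrm{Id}\big].$$
The map $\mathsf A\mapsto\nabla^2Q$ is self-adjoint on the finite-dimensional space of symmetric matrices. Diagonalizing it, we get
$$\langle\nu,Q\rangle_2=\tfrac12\mathsf A:\nabla^2Q\le C|Q|^2 .$$

Let $P_2$ be the quadratic part of $P$. By (11), $|P_2+Q|\le C\eta$. We have $P_2=0$ unless $(s,k)=(1,1)$. In that case $P_2$ contains only the monomials $x_ix_n$ with $i<n$. Their coefficients in $Q$ are fixed multiples of $\langle m,\theta_i\theta_n\rangle$, and so are $O(\delta^{1/2}N)$ by (10). Thus for all types
$$|P_2|+|Q|\le C\eta+C\delta^{1/2}N .$$

The affine part of (11) and the bound $|T_1\nu|\le CN$ now give $|P|\le C(\eta+N)$. So (12) becomes
$$cN^2\le C\eta(N+\eta)+C\delta N^2 .$$
For small $\delta$ this yields $N\le C\eta$, and hence $|P|\le C\eta$. ∎

From now on, $\delta$ is fixed for each type so that Proposition 6 holds. It depends on $V$ only through $k$.

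## 5. Producing these directions by changing the data

Fix $a\in X_+$ and put $\Lambda=\Lambda_a$. For $b\in X$, let $\dot\phi_b$ be the derivative of $\phi_a$ in the direction $b$. Let $\mu_b\in H^{-s}_\Lambda$ be the unique element such that
$$z_b=G\mu_b+\dot\phi_b\quad\text{vanishes on }\Lambda .$$
The next lemma is a simple case of Mignot's linearization [Mi].

**Lemma 7.** *If $t\mapsto\lambda_{a+tb}\in H^{-s}$ is differentiable at $t=0$, then its derivative is $\mu_b$.*

*Proof.* The derivative $\mu$ is supported in $\Lambda$, since the contact sets eventually lie in any neighbourhood of $\Lambda$. The continuous functions $z_t=(v_{a+tb}-v_a)/t$ converge in $H^s_{\rm loc}$ to $z=G\mu+\dot\phi_b$.

For $t>0$ the negative part $z_t^-$ is zero at every point of $\Lambda$. It annihilates $H^{-s}_\Lambda$, being the weak limit of $(z_t^--\tau)^+$ as $\tau\downarrow0$. Since $z_t^-\rightharpoonup z^-$, the function $z^-$ vanishes on $\Lambda$. Using $t<0$, so does $z^+$. ∎

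**Lemma 8.** *Suppose, after a rigid motion and a dilation, that $B_2\subset\Omega$ and $F:=\Lambda\cap\overline B_1\subset W$. In (C), suppose also that $v\le|x|^2$ in $B_1$. Then each $\bar{\mathbf w}_P$ lies in the $\|\cdot\|_*$-closure of $\{(z_b,\mu_b):b\in X\}$.*

*Proof.* Take $\zeta\in C_c^\infty(B_1)$ equal to $1$ near $\overline B_{1/2}$.

*Problems (F) and (F∞).* Here $\dot\phi_b=-b$. The linear problem makes sense for any $\dot\phi\in H^s_{\rm loc}(\Omega)$, and its solution $\mu\in H^{-s}_\Lambda$ depends continuously on $\dot\phi$. For $\dot\phi=\zeta\bar z-G\bar\mu$ the solution is $(\zeta\bar z,\bar\mu)$.

In $B_{1/2}$ this $\dot\phi$ equals the smooth function $P+\mathcal R\bar\mu$. It can therefore be approximated by elements of $C^\infty(\overline\Omega)$ in $H^s_{\rm loc}(\Omega)$ and in $C^3(\overline B_\rho)$ simultaneously. The corresponding pairs converge in $\|\cdot\|_*$.

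*Problems (C) and (S).* We use the Lax–Malgrange duality proof of Runge's theorem. Let $\mathcal O=\Omega$ in (C) and $\mathcal O=\mathbf B$ in (S), and put $\mathcal D=\mathcal O\setminus\Lambda$. In (S), take the balls and $\zeta$ in $\mathbb R^{n+1}$, and identify $z_b$ and $\bar z$ with their natural even extensions, which satisfy $-\Delta z=2\mu\otimes\delta_0$.

By Hahn–Banach, a function in $H^1_0(\mathcal O)$ vanishes on $\Lambda$ exactly when it lies in $H_0^1(\mathcal D)$. So $z_b$ solves the Dirichlet problem in $\mathcal D$ with data $b$ on $\partial\mathcal O$ and $0$ on $\Lambda$. Also $\bar z$ is harmonic in $\mathcal D$, and $\zeta\bar z\in H^1_0(\mathcal D)$.

On the span of these pairs, $\|(z,\mu)\|_*\le C\|z\|_{H^1(B_{4\rho})}$, by trace and interior estimates. It therefore suffices to show that a functional $T\in H^1(B_{4\rho})^*$ which annihilates $z_b$ for all smooth $b$ also annihilates $\bar z$. In (S) we may allow non-even $b$ and symmetrize afterwards.

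Let $\Phi\in H^1_0(\mathcal D)$ satisfy $\int\nabla\Phi\cdot\nabla h=T(h)$ for all $h\in H^1_0(\mathcal D)$. It is harmonic in $\mathcal D\setminus\overline B_{4\rho}$ and smooth up to $\partial\mathcal O$. If $\tilde b$ is a smooth extension of $b$ supported near $\partial\mathcal O$, then
$$0=T(z_b-\tilde b)=-\int\nabla\Phi\cdot\nabla\tilde b=-\int_{\partial\mathcal O}b\,\partial_\nu\Phi .$$
So $\Phi$ has zero Cauchy data on $\partial\mathcal O$. By unique continuation, it is zero on every component of $\mathcal D\setminus\overline B_{4\rho}$ whose closure meets $\partial\mathcal O$.

In (S) there are no other components. In (C), let $x'$ lie in another component. The function $v(x)-|x-x'|^2/(2n)$ is harmonic there, positive at $x'$, and nonpositive on $\Lambda$. It is therefore positive at some point of $\partial B_{4\rho}$. This gives
$$|x'|\le4\rho(1+\sqrt{2n})<\tfrac12 .$$
In both cases $\Phi$ is supported in $\overline B_{1/2}$. Hence
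$$T(\bar z)=T(\zeta\bar z)=\int\nabla\Phi\cdot\nabla\bar z=0 .\qquad∎$$

## 6. Proofs of the theorems

Call a datum *bad* if its solution has a degenerate point. For $\frac12<s<1$ we require that point to be quadratic. We first show that the bad data form a shy set.

### Step 1: the measure

The space $X$ is a separable Fréchet space. Fix a dense sequence $(b_i)$ in it. For a finite index set $J$ and $t\in\mathbb R^J$, write $t\cdot b=\sum_{i\in J}t_ib_i$. Call a Borel set $\mathcal B\subset X$ *$J$-null* if $\{t:a+t\cdot b\in\mathcal B\}$ is Lebesgue null for every $a\in X$.

Choose $\epsilon_i>0$ so that $\sum\epsilon_it_ib_i$ converges uniformly for $t\in[-1,1]^{\mathbb N}$. Let $\mathbb P$ be the law of this sum when the $t_i$ are independent and uniform. It has compact support. By Fubini's theorem, every translate of a $J$-null set is $\mathbb P$-null. So it suffices to cover the bad data by countably many such sets.

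By (2), the map $t\mapsto\lambda_{a+t\cdot b}$ is locally Lipschitz with values in a Hilbert space. By Rademacher's theorem, the Borel set of $a\in X_+$ for which it is not differentiable at $t=0$ is $J$-null. We discard these sets for all $J$.

### Step 2: normalizing a degenerate point

A *frame* is a translation $A(x)=x_0+x$, except for types with $(s,k)=(1,1)$. For those it is a map $A(x)=x_0+O_ex$. Here $e$ lies in the closed upper hemisphere, and $O_e$ is a rotation, smooth in $e$, that takes the last coordinate vector to $e$. **In every case the frames depend on $d-1$ parameters.**

For $r>0$, let $\mathcal A_r$ be the compact set of frames with $x_0\in\Omega$ and $\operatorname{dist}(x_0,\partial\Omega)\ge3r$. For $A\in\mathcal A_r$ put
$$\mathbf w_{a,A}(x)=\big(r^{-2s}v_a(A(rx)),\ \lambda_a(A(rx))\big).$$

For fixed $r$, this pair is continuous in $a$ with respect to $\|\cdot\|_*$, by (1) and (2). Moreover, for $A'$ near $A$ and locally uniformly in $a$,
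$$\|\mathbf w_{a,A}-\mathbf w_{a,A'}\|_*\le C|A-A'| . \tag{13}$$
To see this, write $v_a=I\lambda_a+h_a$, where $h_a=\phi_a-\mathcal R\lambda_a$ is smooth. The operator $I$ commutes with rigid motions. The argument for (2), applied to $v_a\circ A$ and $v_a\circ A'$, therefore bounds $\|\lambda_a\circ A-\lambda_a\circ A'\|_{H^{-s}}$ by a local $C^1$ norm of $h_a\circ A-h_a\circ A'$. That difference is $O(|A-A'|)$ in $C^3_{\rm loc}$, which gives (13).

Now let $a$ be bad, with degenerate point $x_0$. We claim there are a type from a fixed countable list, a rational $r>0$, and a frame $A\in\mathcal A_r$ centred at $x_0$, such that $\mathbf w_{a,A}$ is flat and the hypotheses of Lemma 8 hold. We take $\sigma$ and $\beta$ rational.

* If $s<\frac12$, take $V=\mathbb R^n$. Flatness follows from (K3) and Lemma 3.
* If $s=\frac12$ and $x_0$ is not quadratic, take $V=\mathbb R^n$ and $\beta\le\alpha$. Again use (K3) and Lemma 3.
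* Suppose $s\ge\frac12$ and $x_0$ is quadratic, with $k=\operatorname{rank}p$ and $(s,k)\ne(1,1)$. Then $s_V<\frac12$. Contact points $x_0+x$ satisfy $\operatorname{dist}(x,\{p=0\})=o(|x|)$. Choose a rational subspace $V$ of codimension $k$ close to $\{p=0\}$, and then $r$ small. The rescaled contact set in $\overline B_1$ then lies in $W$. The required bound on $\lambda$ is Lemma 3 if $s<1$, and is trivial if $s=1$.
* Suppose $s=1$ and $p=\frac12(e\cdot x)^2$. By (K2), the rescaled contact set in $\overline B_1$ lies in $\{|x_n|\le Cr^{\alpha/2}|x|^{1+\alpha/2}\}$. So it lies in $W$ if $\beta\le\alpha/2$ and $r$ is small. Since $\|\mathbf 1_W(\tau\,\cdot)\|_{L^2(S)}\le C\tau^{\beta/2}$, the multiplier has the required decay. In this case flatness is understood after subtracting $\frac12x_n^2$ from the first component. This fixed term cancels in all differences below.

In (C), the bound $v\le|x|^2$ holds for small $r$ because $p\le\frac12|x|^2$. This proves the claim. Call such a pair $(a,A)$ *normalized*.

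If $(a,A)$ and $(a',A')$ are normalized with the same type and the same $r$, then the sign conditions in (1) give
$$\mathbf w_{a',A'}-\mathbf w_{a,A}\in\mathcal N . \tag{14}$$

### Step 3: a transverse family

Let $(a,A)$ be normalized, with $a$ not discarded in Step 1. Choose a basis $P_1,\dots,P_d$ of $\mathcal P$. By Lemma 8 and the density of $(b_i)$, we can choose distinct indices $i_1,\dots,i_d$ whose rescaled linearized pairs are as close as we wish to $\bar{\mathbf w}_{P_1},\dots,\bar{\mathbf w}_{P_d}$. Put $J=\{i_1,\dots,i_d\}$.

By Proposition 6, the rescaled linearized pair in the direction $t\cdot b$ then has distance at least $c|t|$ from $\mathcal N$, for all $t\in\mathbb R^J$. By differentiability and Lemma 7, there is an integer $l\ge1$ such that
$$\operatorname{dist}_*\big(\mathbf w_{a+t\cdot b,A}-\mathbf w_{a,A},\,\mathcal N\big)\ge\frac{|t|}l\qquad\text{whenever }|t|<\frac1l\text{ and }a+t\cdot b\in X_+ . \tag{15}$$

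### Step 4: counting parameters

Fix the type, $r$, $J$ and $l$. There are countably many choices. Let $Z$ be the closure in $X_+\times\mathcal A_r$ of the set of normalized pairs that satisfy (15). By continuity, (15) holds on $Z$, and for any two points of $Z$ the difference in (14) has distance zero from $\mathcal N$. The projection of $Z$ to $X_+$ is relatively closed, since $\mathcal A_r$ is compact.

Let $(a,A)$ and $(a',A')$ be nearby points of $Z$ with $a'=a+t\cdot b$ and $|t|<1/l$. By (15), (14) and (13),
$$\frac{|t|}l\le\operatorname{dist}_*(\mathbf w_{a',A}-\mathbf w_{a,A},\mathcal N)\le\|\mathbf w_{a',A}-\mathbf w_{a',A'}\|_*\le C|A-A'| .$$

Fix any $a_0\in X$. On the set $\{(t,A):(a_0+t\cdot b,A)\in Z\}$, this estimate shows that $t\in\mathbb R^d$ is locally a Lipschitz function of $A$. Since $A$ has only $d-1$ parameters, the set of such $t$ is Lebesgue null. So the projection of $Z$ is $J$-null.

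These projections, together with the sets discarded in Step 1, cover all bad data. Hence the bad data form a shy set.

### Conclusion

In Theorem 1, the bad set is closed in $X_+$ by (K1), since the contact sets stay locally in a fixed compact subset of $\Omega$. Being closed and shy, it is nowhere dense. Outside it every free boundary point is regular, so the free boundary is smooth by (K1). Positivity of $\lambda$ in the interior of $\Lambda$ holds by the definition of degenerate points. This proves Theorem 1.

The first assertion of Theorem 2 has also been proved. For the second, it remains to see that every degenerate point is quadratic when $\Delta\psi<0$ on $\{\psi\ge0\}$. This is due to Barrios, Figalli and Ros-Oton [BFR], and the argument is short.

In (F∞) we have $\Lambda\subset\{\psi\ge0\}$ and $-\Delta u=(-\Delta)^{1-s}\lambda$. At a zero of $\lambda$ away from the free boundary, the right side is nonpositive, because $\lambda\ge0$. This excludes zeros of $\lambda$ in the interior of $\Lambda$, where $-\Delta u=-\Delta\psi>0$. It also gives $\Delta v\ge c>0$ in $\{v>0\}$ near $\Lambda$. The maximum principle then yields $\sup_{B_r(x_0)}v\ge c'r^2$ at every free boundary point. By (K3), every degenerate point is quadratic, and we conclude as for Theorem 1. ∎

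## References

[BFR] B. Barrios, A. Figalli, X. Ros-Oton, *Global regularity for the free boundary in the obstacle problem for the fractional Laplacian*, Amer. J. Math. 140 (2018).

[BG] O. Burkovska, M. Gunzburger, *Regularity and approximation analyses of nonlocal variational equality and inequality problems*, arXiv:1804.10282.

[Ca] L. Caffarelli, *The regularity of free boundaries in higher dimensions*, Acta Math. 139 (1977); *The obstacle problem revisited*, J. Fourier Anal. Appl. 4 (1998).

[CC] M. Carducci, R. Colombo, *Generic regularity of free boundaries in the obstacle problem for the fractional Laplacian*, arXiv:2412.16066.

[CSS] L. Caffarelli, S. Salsa, L. Silvestre, *Regularity estimates for the solution and the free boundary of the obstacle problem for the fractional Laplacian*, Invent. Math. 171 (2008).

[Ei] S. Eilertsen, *On weighted positivity and the Wiener regularity of a boundary point for the fractional Laplacian*, Ark. Mat. 38 (2000).

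[FR] X. Fernández-Real, X. Ros-Oton, *Free boundary regularity for almost every solution to the Signorini problem*, Arch. Ration. Mech. Anal. 240 (2021).

[FRS] A. Figalli, X. Ros-Oton, J. Serra, *Generic regularity of free boundaries for the obstacle problem*, Publ. Math. IHÉS 132 (2020).

[FS] A. Figalli, J. Serra, *On the fine structure of the free boundary for the classical obstacle problem*, Invent. Math. 215 (2019).

[FT] X. Fernández-Real, C. Torres-Latorre, *Generic regularity of free boundaries for the thin obstacle problem*, Adv. Math. 433 (2023).

[GP] N. Garofalo, A. Petrosyan, *Some new monotonicity formulas and the singular set in the lower dimensional obstacle problem*, Invent. Math. 177 (2009).

[GR] N. Garofalo, X. Ros-Oton, *Structure and regularity of the singular set in the obstacle problem for the fractional Laplacian*, Rev. Mat. Iberoam. 35 (2019).

[HSY] B. Hunt, T. Sauer, J. Yorke, *Prevalence: a translation-invariant "almost every" on infinite-dimensional spaces*, Bull. Amer. Math. Soc. 27 (1992).

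[JN] Y. Jhaveri, R. Neumayer, *Higher regularity of the free boundary in the obstacle problem for the fractional Laplacian*, Adv. Math. 311 (2017).

[Ki] S. Kim, *Generic regularity for the classical obstacle problem in dimension five*, arXiv:2611.39276.

[KN] D. Kinderlehrer, L. Nirenberg, *Regularity in free boundary problems*, Ann. Scuola Norm. Sup. Pisa 4 (1977).

[KRS] H. Koch, A. Rüland, W. Shi, *Higher regularity for the fractional thin obstacle problem*, New York J. Math. 25 (2019).

[Mi] F. Mignot, *Contrôle dans les inéquations variationelles elliptiques*, J. Funct. Anal. 22 (1976).

[Mo] R. Monneau, *On the number of singularities for the obstacle problem in two dimensions*, J. Geom. Anal. 13 (2003).

[MS] J. Mallet-Paret, G. Sell, *Inertial manifolds for reaction diffusion equations in higher space dimensions*, J. Amer. Math. Soc. 1 (1988).

[Sc] D. Schaeffer, *An example of generic regularity for a non-linear elliptic equation*, Arch. Ration. Mech. Anal. 57 (1974).

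[We] G. S. Weiss, *A homogeneity improvement approach to the obstacle problem*, Invent. Math. 138 (1999).
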